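\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\title{On Thoma's theorem for the basic representations
of affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\B}{\mathbf B}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be the basic representation of an affine Lie algebra of type
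$A^{(1)}$, $D^{(1)}$ or $E^{(1)}$, viewed as a polynomial ring through
its principal realization. We find all specializations of this ring
which are nonnegative on the canonical basis. They depend on one real
number and on one sequence for each node of the finite Dynkin diagram.
As an application, we determine the boundary of the branching graph of
the cyclotomic quiver Hecke algebras of level one in these types.
\end{abstract}

\section{Introduction}

Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$, with Dynkin
diagram $I$ and Coxeter number $h$. Let $V$ be the basic representation
of the affine Lie algebra $\hat\g$, and $f$ the sum of the Chevalley
generators $f_j$. The matrix of $f$ in the canonical basis of $V$ has
nonnegative integer entries, so it defines a graded graph. By theorems
of Kang and Kashiwara \cite{KK}, Rouquier \cite{R}, and Varagnolo and
Vasserot \cite{VV}, this is the branching graph of the level one
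cyclotomic quiver Hecke algebras $R_0\to R_1\to\cdots$ in characteristic
zero. Its vertices are the indecomposable projective modules, and $f$ is
induction. In type $A^{(1)}_{h-1}$, it is the branching graph of the
Hecke algebras of the symmetric groups at a primitive $h^{th}$ root of
unity \cite{A}.

The boundary problem of Vershik and Kerov asks, for a graded graph, for
all its nonnegative harmonic functions. Here these are the linear forms
$\varphi$ on $V$ which are nonnegative on the canonical basis and satisfy
$\varphi(fv)=\varphi(v)$. After normalization, they are the states on
$K_0$ of the limit of the algebras $R_n$. For the Young graph, which is
the case of type $A_\infty$, the answer is Thoma's theorem \cite{T},
\cite{VK1}. It is equivalent to the classification of totally positive
sequences \cite{ASW}, \cite{E}. The problem has since been solved for
Hecke algebras with a generic parameter \cite{VK2}, for shifted diagrams
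\cite{N}, and for the Jack and Macdonald deformations of the Young graph
\cite{KOO}, \cite{M}. All these graphs have explicit edge multiplicities.

In affine type the algebras are not semisimple, and no closed formula
for the edge multiplicities is available. The closest results we know
are in type $A$ and concern other graphs. Wenzl \cite{W} constructed
traces which factor through semisimple quotients of the Hecke algebras,
and Lecouvey and Tarrago \cite{LT} found the finite dimensional boundary
of the graph of $k$-Schur functions. We know of no published
determination of the boundary for the canonical basis in any affine type.

In this article we solve the problem for all three series at once. The
centralizer $\s$ of $f$ in the negative part of $\hat\g$ is abelian, and
$V$ is the polynomial ring on $\s$. The elements of $\s$ of degree $m$
may be written $p_{m,x}$, where $x=(x_i)_{i\in I}$ runs through the
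eigenspace of the adjacency matrix of $I$ for the eigenvalue
$2\cos(m\pi/h)$. Theorem \ref{main} says that the extreme harmonic forms
are exactly the ring homomorphisms given by $f\mapsto1$ and
$$
p_{m,x}\longmapsto\sum_{i\in I}x_i\sum_{k\ge1}r_{ik}^m\qquad(m\ge2),
$$
where $r_{i1}\ge r_{i2}\ge\cdots\ge0$ and $\sum_{i,k}m_ir_{ik}\le1$. Here
$(m_i)$ is the positive eigenvector which corresponds to
$f$.\footnote{We do not treat higher levels, the other affine types, or
quiver Hecke algebras in positive characteristic.}

The proof replaces explicit formulas by the behavior of the canonical
basis near extremal vectors. In section 4 we use this behavior to
construct the positive forms. For the converse, we move the extremal
vector to infinity and obtain a function on a loop group. It is an
eigenfunction for $\s$ on the left and for the homogeneous Heisenberg
algebra on the right, and the classical theorem describes the right
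eigenvalue. The two eigenvalues are compared in sections 5 and 6 by
factorizing rational loops. This produces entire functions of
exponential type, whose zeros we locate by a controllability argument.
One inequality then remains, and it is proved in section 7.

\section{Preliminaries}

We take $\g$ to be split over $\R$, with triangular decomposition
$\fu^-\oplus\h\oplus\fu$. We identify $\h$ with $\h^*$ by the invariant
form for which roots have square length $2$. Let $Q$ be the root lattice,
$\alpha_i$ and $\varpi_i$ the simple roots and the fundamental weights,
$\rho=\sum\varpi_i$, and $\theta=\sum a_i\alpha_i$ the highest root.
Choose Chevalley root vectors with $(x_\alpha,x_{-\alpha})=1$. Let $G$ be
the complex adjoint group, $H\subset B$ the subgroups given by $\h$ and
$\h\oplus\fu$, and $L(\lambda)$ the simple $\g$-module with highest
weight vector $u_\lambda$.

We realize $\hat\g$ as $\g[z,z^{-1}]\oplus\R K$ with
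$$
[xz^a,yz^b]=[x,y]z^{a+b}+b\,\delta_{a+b,0}(x,y)K.
$$
The Chevalley generators are $f_i=x_{\alpha_i}$ and $e_i=x_{-\alpha_i}$,
for $i\in I$, together with $f_0=x_{-\theta}z$ and $e_0=x_\theta z^{-1}$.
Put
$$
f=f_0+\sum_{i\in I}f_i,\qquad e=e_0+\sum_{i\in I}a_ie_i,
$$
so that $[e,f]=K$. The $f_j$ generate $\n=\n_-\oplus\n_0\oplus\n_+$, where
$$
\n_-=z\fu^-[z],\qquad \n_0=z\h[z],\qquad \n_+=\fu[z].
$$
Let $U=U(\n)$. A product of $f_j$'s is called a {\bf word}. We grade
$\hat\g$ by $\deg f_j=1$ and $\deg e_j=-1$. The automorphism $\delta_t$
which multiplies degree $m$ by $t^m$ is given on loops by
\begin{equation}\label{scaling}
(\delta_tx)(z)=\Ad(t^\rho)\,x(t^hz).
\end{equation}

The basic representation $V$ is generated by a vector $v_0$ with
$\g[z^{-1}]v_0=0$ and $Kv_0=v_0$. Let $\B$ be the canonical basis of $U$
at $q=1$. Then $\B v_0\setminus\{0\}$ is the canonical basis of $V$.
Products of elements of $\B$ are nonnegative combinations of $\B$
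\cite[Theorem 14.4.13]{L}. The $e_j$ and $f_j$ act on the canonical basis
of $V$ by nonnegative matrices \cite{KK}, \cite{VV}.

For $\beta\in Q$, let $v_\beta$ be the extremal vector of $\h$-weight
$\beta$ which belongs to the canonical basis. The homogeneous realization
\cite[\S14.8]{Kc} says that $V$ is a free $U(\n_0)$-module on the
$v_\beta$, and that, for $F\in U(\n_0)$,
\begin{equation}\label{vertex}
\sum_{k\in\Z}w^{k-1}(x_\alpha z^k)Fv_\beta=\pm w^{(\alpha,\beta)}
\exp\Bigl(\sum_{k\ge1}\frac{w^k}{k}\,\alpha z^k\Bigr)F'v_{\alpha+\beta}.
\end{equation}
Here $F'$ is obtained from $F$ by substituting
$\eta z^k-(\alpha,\eta)w^{-k}$ for $\eta z^k$. In particular,
\begin{equation}\label{threshold}
(x_\alpha z^k)v_\beta=
\begin{cases}0&(k\le(\alpha,\beta))\\
\pm v_{\alpha+\beta}&(k=(\alpha,\beta)+1).\end{cases}
\end{equation}

We need three further results. For the first, see also \cite[\S6]{AKT}.

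\begin{prop}[{\cite[Proposition 4.1]{K}}]\label{Kashiwara}
For $b\in\B$, the vector $bv_\beta$ is zero or belongs to the canonical
basis of $V$.
\end{prop}

Let $\pr:U\to U(\n_0)$ be the projection along $\n_-U+U\n_+$. If $u$ has
$\h$-weight $0$, then $u-\pr(u)$ lies in both $\n_-U$ and $U\n_+$.

\begin{thm}[{\cite{BCP}, \cite[Theorem 3.13]{BN}}]\label{PBW}
There are signs $\epsilon_i$, for $i\in I$, with the following property.
Identify $U(\n_0)$ with a tensor product of rings of symmetric functions,
the $k^{th}$ power sum of the $i^{th}$ factor being
$\epsilon_i^k\alpha_iz^k$. For a tuple $\tau=(\tau^i)_{i\in I}$ of
partitions, let $S_\tau$ be the product of the corresponding Schur
functions. Then $\pr(\B)\setminus\{0\}$ is the set of all $S_\tau$.
\end{thm}

This is the specialization at $q=1$ of the triangularity between $\B$ and
the affine PBW basis. The purely imaginary PBW vectors are the $S_\tau$,
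and each PBW vector which occurs off the diagonal involves a real root
vector.\footnote{To reverse the order of the PBW factors, apply the
anti-automorphism which fixes the $f_j$. This and other changes of
convention only alter the $\epsilon_i$ or transpose the partitions. The
values of the $\epsilon_i$ will not be needed.}

\begin{thm}[\cite{E}, \cite{T}]\label{Thoma}
A real homomorphism of the ring of symmetric functions which is
nonnegative on Schur functions sends $\exp(-\sum_{k\ge1}p_ku^k/k)$ to
$$
\exp(-cu)\prod_{k\ge1}\frac{1-y_ku}{1+y'_ku},
$$
for some $c,y_k,y_k'\ge0$ with $\sum(y_k+y_k')<\infty$.
\end{thm}

Let $\s_m$ be the degree $m$ part of the centralizer of $f$ in
$\g[z,z^{-1}]$, and put $\s=\bigoplus_{m\ge1}\s_m$. Let
$\zeta=\exp(2\pi\sqrt{-1}/h)$ and $\sigma=\Ad(\zeta^\rho)$. Kostant
\cite{Ko} showed that $f(z_0)$ is regular semisimple for
$z_0\in\C^\times$, and that $\sigma$ acts on its centralizer $\ft(z_0)$
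as a Coxeter element. Evaluation at $z_0$ identifies $\s_m\otimes\C$ with
the $\zeta^m$-eigenspace of $\sigma$ in $\ft(z_0)$. Thus $\s$ is abelian,
$\s_1=\R f$, $e\in\s_{-1}$, and $\s_m=0$ if $h$ divides $m$. The principal
realization \cite[\S14.6]{Kc} says that $V$ is a free $U(\s)$-module on
$v_0$.

We let $U$ act on the full dual $V^*$ by $(\varphi u)(v)=\varphi(uv)$.

\begin{defn}
A form $\varphi\in V^*$ is {\bf positive} if it is nonnegative on the
canonical basis. It is {\bf harmonic} if, in addition, $\varphi f=\varphi$
and $\varphi(v_0)=1$.

For $\chi\in\s^*$, let $\varphi_\chi$ be the unique form with
$\varphi_\chi(v_0)=1$ and $\varphi_\chi a=\chi(a)\varphi_\chi$, for
$a\in\s$. We call $\chi$ {\bf positive} if $\varphi_\chi$ is positive.
\end{defn}

The next lemma is proved in the same way as the ring theorem of Vershik
and Kerov.

\begin{lemma}\label{ring}
Let $M\subset V^*$ be a $U$-submodule and $c>0$. Each extreme ray of the
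cone of positive $\varphi\in M$ with $\varphi f=c\varphi$ is spanned by
some $\varphi_\chi$.
\end{lemma}
\begin{proof}
Let $\varphi$ span an extreme ray and let $a\in\s_m$. Since $f^m$ is the
sum of all words of length $m$, both $Cf^m\pm a$ are nonnegative
combinations of words when $C$ is large. They commute with $f$. Hence the
forms $\varphi(Cf^m\pm a)$ lie in the cone, and their sum is
$2Cc^m\varphi$. So $\varphi a$ is a multiple of $\varphi$.
\end{proof}

Define $\chi_0\in\s^*$ by $\chi_0(f)=1$ and $\chi_0(\s_m)=0$, for $m\ge2$.

\begin{lemma}\label{bounds}
Let $\chi$ be positive and $\gamma\ge0$.
\begin{itemize}
\item[(1)] $\chi+\gamma\chi_0$ is positive.
\item[(2)] Let $\beta\ne0$, let $n$ be the degree of $v_\beta$, and let
$\ell$ be the length of the translation by $\beta$ in the affine Weyl
group. Then
$$
\varphi_\chi(v_\beta)\le\frac{(\chi(f)\ell)^n}{n!},\qquad
\varphi_{\chi+\gamma\chi_0}(v_\beta)\ge\Bigl(\frac\gamma\ell\Bigr)^n.
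$$
\end{itemize}
\end{lemma}
\begin{proof}
(1) We have $[e,f]=K$ and $[e,\s_m]=0$ for $m\ge2$. Thus
$\varphi_{\chi+\gamma\chi_0}=\varphi_\chi\circ\exp(\gamma e)$.

(2) A reduced expression gives
$v_\beta=f_{j_1}^{(k_1)}\cdots f_{j_\ell}^{(k_\ell)}v_0$ and
$e_{j_\ell}^{(k_\ell)}\cdots e_{j_1}^{(k_1)}v_\beta=v_0$. Put
$D=k_1!\cdots k_\ell!$. Keeping one word of $f^n$, we get
$D\varphi_\chi(v_\beta)\le\chi(f)^n$. Keeping one monomial of
$\exp(\gamma e)$, we get
$\varphi_{\chi+\gamma\chi_0}(v_\beta)\ge\gamma^nD/n!$. Now use
$n!/D\le\ell^n$.
\end{proof}

\section{Perron weights}

We use the Perron-Frobenius theorem in the following form \cite{Bi}. If
an endomorphism of a finite dimensional real vector space preserves a
closed convex cone which spans the space and contains no line, then its
spectral radius is an eigenvalue, with an eigenvector in the cone.

\begin{lemma}\label{Perron}
Among the weights of $\ft(\epsilon_i)$ in $L(\varpi_i)$, exactly one
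maximizes the real part of the value at $f(\epsilon_i)$. It is an extremal
weight, and its value is the spectral radius of $f(\epsilon_i)$.
\end{lemma}
\begin{proof}
Let $U$ act on $L(\varpi_i)$ by evaluation at $\epsilon_i$, and let $u^*$
be the coordinate of the highest weight vector. The form
$u\mapsto u^*(uu_{\varpi_i})$ factors through $\pr$, and it sends each
$S_\tau$ to $0$ or $1$. By Theorem \ref{PBW} it is nonnegative on $\B$,
hence on words. Consider the closed cone generated by the images of
$u_{\varpi_i}$ under words. It spans $L(\varpi_i)$. It contains no line,
since the images of $u^*$ under words are nonnegative on it and span the
dual space. Therefore the spectral radius of $f(\epsilon_i)$ is an
eigenvalue.

It follows that all weights of maximal real part take this same value.
They are the weights on a face of the weight polytope. An edge of this
face would be parallel to a root vanishing on $f(\epsilon_i)$, which is
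regular. So the face is a vertex.
\end{proof}

\begin{defn}
We call this weight the {\bf Perron weight} $\mu_i$, and put
$m_i=\mu_i(f(\epsilon_i))>0$. For $r\ge0$, define $\chi_{i,r}\in\s^*$ by
$$
\chi_{i,r}(a)=r^m\mu_i(a(\epsilon_i))\qquad(a\in\s_m).
$$
\end{defn}

These values are real, because $m_i$ is a simple real eigenvalue. Fix a
sign $\epsilon$ and choose positive roots for $\ft(\epsilon)$ whose
values at $f(\epsilon)$ have nonnegative real part. Then the $\mu_i$ with
$\epsilon_i=\epsilon$ are the corresponding fundamental weights. In
particular, they are linearly independent.

The following computation in the Coxeter plane makes $\chi_{i,r}$
explicit. It is familiar from affine Toda theory \cite{FLO}, and the
eigenvalues $m_i$ also appear in \cite{MRV}.

\begin{prop}\label{eigenvectors}
The map $a\mapsto(\chi_{i,1}(a))_{i\in I}$ is an isomorphism from $\s_m$
onto the eigenspace of the adjacency matrix of $I$ for the eigenvalue
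$2\cos(m\pi/h)$.
\end{prop}
\begin{proof}
Put $q=\exp(\pi\sqrt{-1}/h)$. Choose a two-coloring $k:I\to\{0,1\}$ and a
positive eigenvector $(n_i)$ of the adjacency matrix. Its eigenvalue is
$q+q^{-1}$. Choose simple roots for $\ft(1)$ so that $\sigma=w_1w_0$, where
$w_k$ is the product of the simple reflections of color $k$. Let
$\lambda_i$ be the fundamental weights, and define $F\in\ft(1)$ by
$\lambda_i(F)=n_iq^{k(i)}$. Then $w_1F=\bar F$ and $w_0F=q^2\bar F$, where
the bar conjugates the coordinates $\lambda_i$. So $\sigma F=\zeta F$, and
$f(1)=cF$ for some $c\in\C^\times$.

For $k\equiv k(i)$ modulo $2$, put
$\lambda_{i,k}=\lambda_i\circ\sigma^{(k-k(i))/2}$. The formula for a simple
reflection gives
$\lambda_{i,k-1}+\lambda_{i,k+1}=\sum_{j\sim i}\lambda_{j,k}$. If
$a\in\s_m$, then $\lambda_{i,k}(a(1))=q^{km}x_i$ with $x_i$ independent of
$k$. Hence $(q^m+q^{-m})x_i=\sum_{j\sim i}x_j$.

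The real part of $q^{-s}F$ is dominant for $0\le s\le1$. Using $w_0$ and
$w_1$, we see that the values at $F$ of the weights of $L(\varpi_i)$ lie
in the polygon with vertices $\lambda_{i,k}(F)=n_iq^k$. Write
$\epsilon_i=(-1)^l$. By \eqref{scaling}, $\Ad(q^{l\rho})$ sends
$a(\epsilon_i)$ to $q^{lm}a(1)$. By Lemma \ref{Perron}, it carries $\mu_i$
to the weight $\lambda_{i,k}$ for which $cq^{k+l}>0$. Thus
$\chi_{i,1}(a)=(|c|/c)^mx_i$. So the map is injective and has image in
the eigenspace. The dimensions agree, since the eigenvalues of the
adjacency matrix are the $2\cos(m\pi/h)$ with $m$ an exponent.
\end{proof}

We denote by $p_{m,x}\in\s_m$ the element which corresponds to the
eigenvector $x$.

\begin{lemma}\label{transversal}
The vector $u_\lambda$ has a nonzero component in every extremal weight
space of $\ft(z_0)$ in $L(\lambda)$.
\end{lemma}
\begin{proof}
It is enough to show that each Borel subgroup whose Lie algebra contains
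$\ft(z_0)$ is opposite to $B$. Write it as $bwBw^{-1}b^{-1}$ with
$b\in B$. We have $e(z_0)\in\ft(z_0)$, and $\Ad(b^{-1})e(z_0)$ has a
nonzero component at each $-\alpha_i$. So every $-w^{-1}\alpha_i$ is
positive, and $w$ is the longest element.
\end{proof}

\section{Construction of positive forms}

\begin{prop}\label{existence}
Let $\gamma\ge0$ and $r_{ik}\ge0$ with $\sum r_{ik}<\infty$. Then
$\gamma\chi_0+\sum_{i,k}\chi_{i,r_{ik}}$ is positive.
\end{prop}
\begin{proof}
Positivity is preserved under pointwise limits. By Lemma \ref{bounds}(1),
it suffices to treat a finite sum $\chi=\sum_j\chi_{i_j,r_j}$ for which
the numbers $z_j=\epsilon_{i_j}r_j^h$ are distinct and nonzero. Define a
character $c$ of $U(\n_0)$ by
$$
c(\eta z^k)=\sum_j(\varpi_{i_j},\eta)z_j^k.
$$
Then $c(S_\tau)$ is a product of Schur polynomials in the $r_j^h$, so it
is nonnegative. Choose $\beta\in Q$ such that
$\lambda=\beta-\sum_j\varpi_{i_j}$ is dominant. Define $\psi\in V^*$ by
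$\psi(Fv_\beta)=c(F)$ and $\psi(Fv_{\beta'})=0$, for $F\in U(\n_0)$ and
$\beta'\ne\beta$. By \eqref{vertex}, for any $v\in V$,
\begin{equation}\label{rational}
\sum_kw^{k-1}\psi((x_\alpha z^k)v)=
w^{(\alpha,\beta)-2}P(w^{-1})\prod_j(1-z_jw)^{-(\alpha,\varpi_{i_j})},
\end{equation}
where $P$ is a polynomial. This is a rational function of degree at most
$(\alpha,\lambda)-2$.

We first show that $\psi$ is positive. If $\alpha$ is negative, then
\eqref{rational} involves only negative powers of $w$. Hence
$\psi\n_-=0$. By Proposition \ref{Kashiwara}, each canonical basis vector
in $U(\n_0)v_\beta$ has the form $bv_\beta$, with $b\in\B$ of $\h$-weight
$0$. Then $\psi(bv_\beta)=c(\pr(b))\ge0$ by Theorem \ref{PBW}.

Next we show that $M=\psi U=\psi U(\n_+)$ is finite dimensional. Put
$p(z)=z^L\prod_j(z-z_j)^L$ and $J=p\,\g[z]$. For large $L$ we have
$\psi J=0$, by \eqref{rational} and the definition of $c$. Since $J$ is an
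ideal of $\n$, the module $M$ vanishes on the $U$-submodule $JV$. If
$(\alpha,\beta')>\deg p$ for some root $\alpha$, then \eqref{threshold}
gives $v_{\beta'}=\pm(x_\alpha z^kp)v_{\beta'-\alpha}\in JV$, for a
suitable $k\ge0$. So $M$ is supported on finitely many of the summands
$U(\n_0)v_{\beta'}$, and only finitely many $\h$-weights of $U(\n_+)$
contribute to $M$. Each weight space of $U(\n_+/\n_+\cap J)$ is finite
dimensional. Thus $\dim M<\infty$.

The kernel of the evaluation map $\n/J\to\bigoplus_j\g$ at the points
$z_j$ is a nilpotent ideal. It is spanned by elements of nonzero
$\h$-weight and by ad-nilpotent elements of $\n_0$ which kill $\psi$. All
of these act nilpotently on $M$. So the composition factors of $M^*$ are
modules over $\bigoplus_j\g$. As $M=\psi U(\n_+)$, their highest weights
are at most $(\varpi_{i_j})_j$, and this weight occurs. Hence the joint
eigenvalues of $\s$ on $M$ are the maps $a\mapsto\sum_j\nu_j(a(z_j))$,
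where $\nu_j$ is any weight of $\ft(z_j)$ in $L(\varpi_{i_j})$. By
\eqref{scaling} and Lemma \ref{Perron}, $\chi$ is the only one whose value
at $f$ has maximal real part.

The positive forms in $M$ make up a closed $f$-stable cone which spans $M$
and contains no line. By the Perron-Frobenius theorem, it contains a
nonzero $\varphi$ with $\varphi f=\chi(f)\varphi$. The cone of such
$\varphi$ has an extreme ray. By Lemma \ref{ring} and the previous
paragraph, this ray is spanned by $\varphi_\chi$.
\end{proof}

\section{Rational loops}

Let $N$ be the group of $g\in G(\C[[z]])$ such that $g(0)$ lies in the
unipotent radical of $B$. By the exponential map, we regard $g\in N$ as a
series $\sum_{d\ge0}g_d$, where $g_d\in U\otimes\C$ has degree $d$. Let
$N^{pol}=N\cap G(\C[z])$. This group is generated by the root subgroups
for the real roots of $\n$. See \cite[chapter 7]{Mq}.

\begin{lemma}\label{tame}
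For $y\in N^{pol}$ there is a constant $C$ such that each $y_d$ is a
combination of words with coefficients of absolute value at most $C^d/d!$.
\end{lemma}
\begin{proof}
The property holds for $\exp(cf_j)$ and is preserved by products. So it
suffices to treat $\exp(x)$, where $x$ is a root vector for a real root
$\beta$ of degree greater than one. We use induction on the degree.
Choose a simple affine root $\alpha_j$ with $n=(\beta,\alpha_j)>0$. The
$\alpha_j$-string through $\beta$ runs from the real root
$\beta-n\alpha_j$ to $\beta$. For a suitable root vector $x'$ for
$\beta-n\alpha_j$, we thus have
$$
\exp(f_j)\exp(x')\exp(-f_j)=\exp(x'+[f_j,x']+\cdots+x).
$$
The left hand side has the property. We obtain $\exp(x)$ from it by
discarding the words whose weight is not a multiple of $\beta$.
\end{proof}

\begin{lemma}\label{factorization}
Let $g\in N\cap G(\C(z))$.
\begin{itemize}
\item[(1)] $g=yb$, for some $y\in N^{pol}$ and $b\in B(\C(z))$ with
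$b(0)=1$.
\item[(2)] Suppose that $g$ is a regular map $\C\setminus\{z_0\}\to G$.
Then the image of $b$ in $H(\C(z))$ is $(1-z/z_0)^\kappa$, where
$(\lambda,\kappa)$ is the order of $g(z)u_\lambda$ at $z_0$, for dominant
$\lambda\in Q$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) The map $z\mapsto g(z)B$ extends to a morphism $\C\to G/B$. It lifts
to $y\in G(\C[z])$, because $B$-bundles on the affine line are trivial.
We may arrange that $y(0)=g(0)$.

(2) The image of $b$ is a regular map $\C\setminus\{z_0\}\to H$ with value
$1$ at $0$, so it has the stated form. As $y(z_0)$ is invertible,
$gu_\lambda$ and $bu_\lambda$ have the same order at $z_0$.
\end{proof}

The loops we shall factorize are the soliton factors of affine Toda
theory. Compare \cite{OTU}. Let $|z_0|=1$, and let $\nu\in\ft(z_0)$ be a
cocharacter of the corresponding maximal torus. Let
$a_m^\nu\in\s_m\otimes\C$ be the element whose value at $z_0$ is the
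component of $\nu$ in the $\zeta^m$-eigenspace of $\sigma$. Put
$$
g_\nu=\exp\Bigl(-h\sum_{m\ge1}\frac{a_m^\nu}{m}\Bigr)\in N.
$$
The point $z_0$ is understood to be part of the datum $\nu$. By
\eqref{scaling},
\begin{equation}\label{soliton}
g_\nu(z_0w^h)=w^{-\rho}\prod_{k=0}^{h-1}(1-\zeta^{-k}w)^{\sigma^k\nu}\;w^\rho.
\end{equation}
So $g_\nu$ is rational in $z$ and regular on $\C\setminus\{z_0\}$. By
Lemma \ref{transversal}, the order of $g_\nu u_\lambda$ at $z_0$ is the
least value of an extremal weight on $\nu$. Hence
\begin{equation}\label{generic}
\kappa(g_\nu)=\nu^-,
\end{equation}
where $\nu^-\in\h$ is the antidominant conjugate of $\nu$. Note also that,
for $|u|=1$, we have $\delta_ug_\nu=g_{\nu'}$ with
$\nu'=\Ad(u^\rho)\nu\in\ft(z_0u^{-h})$.

Let $N_{\ge0}$ be the semigroup generated by the $\exp(cf_j)$ with
$c\ge0$. The next result says that, for Perron weights, an element of
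$N_{\ge0}$ can turn the antidominant exponent in \eqref{generic} into the
dominant one. The proof is the usual argument for local controllability
at an equilibrium, by linearization.

\begin{prop}\label{control}
Let $d\ge1$ and $\nu=d\mu_i\in\ft(\epsilon_i)$. Then there exists
$n\in N_{\ge0}$ such that $\kappa(g_\nu n)=d\varpi_i$.
\end{prop}
\begin{proof}
Write $\epsilon=\epsilon_i$, and $z=\epsilon w^h$ with $w$ near $1$. Let
$P$ be the stabilizer of the line through $u_{\varpi_i}$. Choose $k\in G$
which conjugates $\h$ to $\ft(\epsilon)$ and $\varpi_i$ to $\mu_i$, and put
$k(z)=w^{-\rho}k$. By Lemma \ref{Perron}, $k(z)P$ is the eigenline of
$f(z)$ in $L(\varpi_i)$ for a simple eigenvalue, whose real part exceeds
that of every other eigenvalue. This line is real when $z$ is real.

Let $A=\R[z]/(z-\epsilon)^{dh}$, and let $X=(G/P)(A)$ be the manifold of
real jets at $\epsilon$. Let $x_*\in X$ be the jet of $k(z)P$, and $x_0$
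the constant jet $P$. The vector fields given by $\s$ vanish at $x_*$. By
Lemma \ref{transversal}, $\exp(Tf(z))P$ converges to $k(z)P$ as
$T\to\infty$, uniformly on a complex neighborhood of $\epsilon$. So
$\exp(Tf)x_0\to x_*$. By Trotter's formula, $\exp(Tf)$ is a limit of
elements of $N_{\ge0}$ in the Lie group $G(A)$. Thus $x_*$ lies in the
closure of $N_{\ge0}x_0$.

We claim that $N_{\ge0}^{-1}x_*$ contains a neighborhood of $x_*$. Since
$f(1)$ is semisimple, the degree $m+1$ part of $\n$ is the sum of
$\s_{m+1}$ and the image under $\ad f$ of the degree $m$ part. So $\n$ is
spanned by $\s$ and the $(\ad f)^lf_j$. As $\n$ maps onto $\g\otimes A$,
there are $0<T_1<\cdots<T_s$ such that the vector fields
$\Ad(\exp(-T_lf))f_j$ span the tangent space at $x_*$. For real
$c=(c_{lj})$, put
$$
\Phi(c)=\prod_{l=1}^s\Bigl(\exp(-T_lf)\prod_j\exp(-c_{lj}f_j)\,
\exp(T_lf)\Bigr)x_*.
$$
Then $\Phi$ is a submersion at $0$. The vector $(1,\dots,1)$ lies in the
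kernel of its differential, because $f$ vanishes at $x_*$. Hence there is
a point $c$ with all coordinates positive at which $\Phi$ is a submersion
and $\Phi(c)=x_*$. In the expression for $\Phi$, drop the last factor
$\exp(T_sf)$, which fixes $x_*$. The other exponentials of $f$ combine to
$\exp(-T_1f)$ and $\exp(-(T_{l+1}-T_l)f)$. Replace each of these by a
sufficiently close element of $N_{\ge0}^{-1}$. The new map still sends a
small ball around $c$ onto a set containing a neighborhood of $x_*$. This
proves the claim.

It follows that $nx_0=x_*$ for some $n\in N_{\ge0}$. Thus
$k(z)^{-1}n(z)=u(z)p(z)$ near $\epsilon$, where $p(z)\in P$, and $u(z)$
lies in the opposite unipotent radical and is congruent to $1$ modulo
$(z-\epsilon)^{dh}$. Both $u$ and $p$ remain regular at $\epsilon$ after
conjugation by $(1-w)^{d\varpi_i}$. By \eqref{soliton}, $g_\nu n$ is
therefore a loop which is regular at $\epsilon$, multiplied on the right
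by $(1-w)^{d\varpi_i}$. Now apply Lemma \ref{factorization}(2).
\end{proof}

\section{Comparison of two eigenvalues}

In this section we fix $\chi$ such that $\chi-\chi_0$ is positive. By
Lemma \ref{bounds}, $\chi$ is positive and $\varphi_\chi(v_\beta)>0$, for
all $\beta$.

\begin{lemma}\label{bieigen}
There exist $\Psi\in U^*$ and a character $c$ of $U(\n_0)$ such that
\begin{itemize}
\item[(i)] $\Psi(1)=1$, and $\Psi$ is nonnegative on $\B$,
\item[(ii)] $\Psi(au)=\chi(a)\Psi(u)$ for $a\in\s$, and $\Psi(U\n_+)=0$,
\item[(iii)] $\Psi(uF)=c(F)\Psi(u)$ for $F\in U(\n_0)$, and
$c(S_\tau)\ge0$ for all $\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the cone of forms which satisfy (ii) and are
nonnegative on $\B$. The value of such a form on a word of length $d$ lies
between $0$ and $\chi(f)^d\Psi(1)$. So the equation $\Psi(1)=1$ defines a
base of $\mathcal K$ which is compact for pointwise convergence. The same
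bound applies to the forms
$$
u\mapsto\varphi_\chi(uv_{2l\rho})/\varphi_\chi(v_{2l\rho})\qquad(l\ge1).
$$
By \eqref{threshold}, each element of $\n_+$ kills $v_{2l\rho}$ when $l$ is
large. Hence a limit point of these forms lies in the base, and
$\mathcal K\ne0$.

Put $(T_\tau\Psi)(u)=\Psi(uS_\tau)$. This preserves (ii), as $\n_0$
normalizes $\n_+$. By Theorem \ref{PBW}, $S_\tau$ is congruent modulo
$U\n_+$ to an element of $\B$. So $T_\tau$ preserves $\mathcal K$.

Enumerate the commuting operators $T_\tau$. If $T$ is the first of them,
the Schauder-Tychonoff theorem gives a fixed point of
$\Psi\mapsto(\Psi+T\Psi)/(\Psi+T\Psi)(1)$ on the base. This is an
eigenvector of $T$ with a nonnegative eigenvalue. The intersection of
$\mathcal K$ with its eigenspace is a nonzero closed cone, stable under all
the $T_\tau$. We repeat the argument on this cone with the second
operator, and so on. By compactness, the resulting bases have a common
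point.
\end{proof}

For $g\in N$, write $\Psi_g(t)=\sum_d\Psi(g_d)t^d$. If $y\in N^{pol}$, then
$\Psi_y$ is an entire function of exponential type, by Lemma \ref{tame}.
If $n\in N_{\ge0}$, then $\Psi_n(t)\ge1$ for $t>0$.

From now on in this section, $|z_0|=1$ and $\nu$ lies in the root lattice
of $\ft(z_0)$. For such $\nu$ and for $\kappa\in Q$, define
$$
E_\nu(t)=\exp\Bigl(-h\sum_{m\ge1}\frac{\chi(a_m^\nu)}{m}t^m\Bigr),\qquad
C_\kappa(t)=\exp\Bigl(-\sum_{k\ge1}\frac{c(\kappa z^k)}{kz_0^k}t^{hk}\Bigr),
$$
and put $Z_\nu=E_\nu/C_{\nu^-}$. The series $E_\nu$ and $C_\kappa$ are
multiplicative in $\nu$ and $\kappa$. Theorem \ref{Thoma} gives
\begin{equation}\label{product}
C_{\alpha_i}(t)=\exp(-c_iu)\prod_{k\ge1}\frac{1-r_{ik}^hu}{1+y'_{ik}u},
\qquad u=\epsilon_it^h/z_0,
\end{equation}
with nonnegative constants which do not depend on $z_0$. This defines the
numbers $r_{i1}\ge r_{i2}\ge\cdots\ge0$.

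\begin{lemma}\label{entire}
The following hold.
\begin{itemize}
\item[(1)] $Z_\nu$ is an entire function of exponential type.
\item[(2)] If $d\ge1$ and $d\varpi_i\in Q$, then $Z_{-d\mu_i}(t)\ne0$ for
$t>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $n\in N^{pol}$, and factorize $g_\nu n=yb$ by Lemma
\ref{factorization}. By Lemma \ref{bieigen}(ii) and (iii),
$$
E_\nu\Psi_n=\Psi_{g_\nu n}=\Psi_y\,C_{\kappa(g_\nu n)}.
$$
For $n=1$, \eqref{generic} gives $Z_\nu=\Psi_y$, which proves (1). For
$\nu=d\mu_i$ and $n$ as in Proposition \ref{control}, we get
$\Psi_n=\Psi_yZ_{-\nu}$. Since $\Psi_y$ is entire and $\Psi_n(t)\ge1$ for
$t>0$, (2) follows.
\end{proof}

\begin{lemma}\label{order}
The order of $Z_\nu$ at a point $t_0>0$ is
$$
\sum\bigl((\mu_i,\nu)-(\varpi_i,\nu^-)\bigr),
$$
where the sum is over the pairs $(i,k)$ with $\epsilon_i=z_0$ and
$r_{ik}t_0=1$.
\end{lemma}
\begin{proof}
By \eqref{product} and Lemma \ref{entire}(1), $C_\kappa$ and $E_\nu$ are
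meromorphic. Their orders at $t_0$ are $(\lambda,\kappa)$ and $(\xi,\nu)$,
for some weights $\lambda$ of $\h$ and $\xi$ of $\ft(z_0)$. Moreover,
\begin{equation}\label{inequality}
(\xi,\nu)\ge(\lambda,\nu^-),\quad\text{for all $\nu$.}
\end{equation}
If $z_0\ne\pm1$, then $\lambda=0$ by \eqref{product}. So $\xi=0$, and we are
done.

Suppose that $z_0=\pm1$, and put $I'=\{i\mid\epsilon_i=z_0\}$. By
\eqref{product}, $(\lambda,\alpha_i)$ is the number of $k$ with
$r_{ik}t_0=1$ if $i\in I'$, and $(\lambda,\alpha_j)\le0$ if $j\notin I'$.
As in section 3, identify $\ft(z_0)$ with $\h\otimes\C$ in such a way that
$\mu_i=\varpi_i$, for $i\in I'$. Then \eqref{inequality} says that
$\lambda-w\xi$ is a nonnegative combination of simple roots, for every
element $w$ of the Weyl group. Lemma \ref{entire}(2) says that
$(\lambda-\xi,\varpi_i)=0$, for $i\in I'$.

Choose $w$ in the subgroup generated by the $s_j$ with $j\notin I'$ such
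that $(w\xi,\alpha_j)\ge0$ for these $j$. Then $\lambda-w\xi$ is a
nonnegative combination of the $\alpha_j$ with $j\notin I'$, and its inner
product with each of them is nonpositive. Hence $\lambda=w\xi$. It follows
that $(\lambda,\alpha_j)=0$ for $j\notin I'$, so $w$ fixes $\lambda$. Thus
$\xi=\lambda=\sum_{i\in I'}(\lambda,\alpha_i)\varpi_i$, which gives the
formula.
\end{proof}

\begin{prop}\label{form}
We have $\sum_{i,k}r_{ik}<\infty$ and
$\chi=\gamma\chi_0+\sum_{i,k}\chi_{i,r_{ik}}$, for some $\gamma\in\R$.
\end{prop}
\begin{proof}
Define $E_\nu^i$ and $Z_\nu^i$ like $E_\nu$ and $Z_\nu$, with $\chi_{i,1}$
in place of $\chi$ and $\eta z^k\mapsto(\varpi_i,\eta)\epsilon_i^k$ in
place of $c$. If $z_0=\epsilon_i$, then
\begin{equation}\label{one}
E_\nu^i(t)=\prod_{k=0}^{h-1}(1-\zeta^{-k}t)^{(\mu_i,\sigma^k\nu)},\qquad
Z_\nu^i(t)=E_\nu^i(t)(1-t^h)^{-(\varpi_i,\nu^-)}.
\end{equation}
In all these functions, the substitution $t\mapsto ut$ with $|u|=1$
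amounts to replacing $(z_0,\nu)$ by $(z_0u^{-h},\Ad(u^\rho)\nu)$. So
$Z_\nu^i$ is always a polynomial with its zeros on the unit circle. Its
order at $1$ is $(\mu_i,\nu)-(\varpi_i,\nu^-)$ if $z_0=\epsilon_i$, and $0$
otherwise. By the same substitution and Lemma \ref{order}, the zeros of
$Z_\nu$ in $\C$ are exactly the zeros of the polynomials
$Z_\nu^i(r_{ik}t)$, counted with multiplicity.

Let $t_1,t_2,\dots$ be these zeros. Since $Z_\nu$ has exponential type,
Lindel\"of's theorem \cite[\S2.10]{Bo} says that the sums
$$
\sum_{|t_l|\le R}\frac1{t_l}=h\sum_{r_{ik}\ge1/R}r_{ik}\,\chi_{i,1}(a_1^\nu)
$$
are bounded in $R$. Choose $\nu$ so that $a_1^\nu$ is a nonzero multiple
of $f$. As $\chi_{i,1}(f)=m_i>0$, we obtain $\sum r_{ik}<\infty$.

By Hadamard's factorization theorem, the coefficient of $t^m$ in
$\log Z_\nu$ is $-\sum_lt_l^{-m}/m$, for $m\ge2$. If $h$ does not divide
$m$, this reads $\chi(a_m^\nu)=\sum_{i,k}\chi_{i,r_{ik}}(a_m^\nu)$. The
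$a_m^\nu$ span $\s_m\otimes\C$, so the two sides agree on $\s_m$ for all
$m\ge2$.
\end{proof}

\section{The sign of $\gamma$}

\begin{prop}\label{sign}
Let $\chi^+=\sum_{i,k}\chi_{i,r_{ik}}$, where $r_{ik}\ge0$ and
$\sum r_{ik}<\infty$. If $\gamma>0$, then $\chi^+-\gamma\chi_0$ is not
positive.
\end{prop}
\begin{proof}
Put $\beta=-2l\rho$ and let $l\to\infty$. In the notation of Lemma
\ref{bounds}, $\ell$ is proportional to $l$, and
$n=h(\beta,\beta)/2+(\rho,\beta)$ is of order $l^2$. If
$\chi^+-\gamma\chi_0$ were positive, we would have
\begin{equation}\label{lower}
\varphi_{\chi^+}(v_\beta)\ge(\gamma/\ell)^n.
\end{equation}

Fix $\eta>0$ and write $\chi^+=\chi'+\chi''$, where $\chi'$ consists of
finitely many of the terms and $\chi''(f)\le\eta$. Let $\chi'_s$ be
obtained from $\chi'$ by multiplying its parameters by $s$. We claim that
the polynomial
$$
P(s)=\varphi_{\chi'_s+\chi''}(v_\beta)
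$$
has degree $O(l)$.

For $a\in\s_m$ and $a'\in\s_{-m}$, the bracket in $\hat\g$ is
$[a',a]=(m/h)(a',a)K$. Indeed, $ma=hz\,da/dz+[\rho,a]$, and
$(a',[\rho,a])=0$ because the two loops commute. Let $g$ be the product,
over the terms $\chi_{i,r}$ of $\chi'$, of the operators
$$
\exp\Bigl(h\sum_{m\ge1}\frac{r^m}{m}a_{-m}^{\mu_i}\Bigr),
$$
and let $g_{-d}$ be its component of degree $-d$. The bracket formula shows
that
$$
P(s)=\sum_{d\ge0}s^d\varphi_{\chi''}(g_{-d}v_\beta).
$$
As in \eqref{soliton}, $g$ is a rational loop. Apply Lemma
\ref{factorization}(1) with $z^{-1}$ in place of $z$ and the opposite Borel
subgroup in place of $B$. We obtain $g=yb$. The factor $b$ fixes $v_\beta$,
since $z^{-1}(\h\oplus\fu^-)[z^{-1}]$ kills $v_\beta$. The factor $y$ is a
product, independent of $l$, of exponentials of real root vectors of
negative degree. The $\h$-weights of $V$ in degrees at most $n$ have norm
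$O(l)$. So each of these root vectors is nilpotent of order $O(l)$ on this
part of $V$. Hence $y$ lowers the degree of $v_\beta$ by at most $O(l)$,
and the claim follows.

Choose $0<s_0\le1$ with $s_0\chi'(f)\le\eta$. By Proposition
\ref{existence} and Lemma \ref{bounds}(2), we have
$0\le P(s)\le(2\eta\ell)^n/n!$ on $[0,s_0]$. Chebyshev's bound for the
growth of a polynomial outside an interval gives
$$
\varphi_{\chi^+}(v_\beta)=P(1)\le(4/s_0)^{O(l)}\frac{(2\eta\ell)^n}{n!}.
$$
We compare this with \eqref{lower}, use $n!\ge(n/3)^n$, and take $n^{th}$
roots. The result is $\gamma\le6\eta\lim\ell^2/n$. The limit is finite and
$\eta$ is arbitrary, which contradicts $\gamma>0$.
\end{proof}

\section{Thoma's theorem}

Let $\Omega$ be the set of families $r=(r_{ik})_{i\in I,\,k\ge1}$ such that
$$
r_{i1}\ge r_{i2}\ge\cdots\ge0\quad\text{and}\quad\sum_{i,k}m_ir_{ik}\le1.
$$
It is compact in the product topology. Identify $V$ with the polynomial
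ring $U(\s)$. For $r\in\Omega$, let $\varphi_r:V\to\R$ be the ring
homomorphism given by
$$
\varphi_r(f)=1,\qquad
\varphi_r(p_{m,x})=\sum_{i\in I}x_i\sum_{k\ge1}r_{ik}^m\quad(m\ge2).
$$

\begin{thm}\label{main}
Let $\g$ be of type $A$, $D$ or $E$.
\begin{itemize}
\item[(1)] $\chi\in\s^*$ is positive if and only if
$$
\chi=\gamma\chi_0+\sum_{i\in I}\sum_{k\ge1}\chi_{i,r_{ik}},
$$
where $\gamma\ge0$, $r_{i1}\ge r_{i2}\ge\cdots\ge0$ and
$\sum r_{ik}<\infty$. These parameters are determined by $\chi$.
\item[(2)] The map $r\mapsto\varphi_r$ is a homeomorphism from $\Omega$
onto the set of extreme harmonic forms.
\item[(3)] Every harmonic form is $\int_\Omega\varphi_r\,d\pi(r)$, for a
unique probability measure $\pi$ on $\Omega$.
\end{itemize}
\end{thm}
\begin{proof}
(1) The condition is sufficient by Proposition \ref{existence}. Suppose
that $\chi$ is positive. Proposition \ref{form}, applied to $\chi+\chi_0$,
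shows that $\chi$ has the stated form with $\gamma\in\R$. Proposition
\ref{sign} shows that $\gamma\ge0$.

Given any such expression for $\chi$, the series $E_\nu$ attached to $\chi$
is an exponential times the convergent product $\prod E_\nu^i(r_{ik}t)$. By
\eqref{one}, its order at $t_0>0$ is the sum of $(\mu_i,\nu)$ over the
pairs $(i,k)$ with $\epsilon_i=z_0$ and $r_{ik}t_0=1$. The $\mu_i$ with
$\epsilon_i=z_0$ are linearly independent. So $\chi$ determines the
$r_{ik}$, and then $\gamma$.

(2), (3) By (1), the $\varphi_r$ are distinct, and they are precisely the
harmonic forms of the shape $\varphi_\chi$. They depend continuously on
$r$, since $r_{ik}\le1/(km_i)$. The harmonic forms make up a compact
metrizable convex set. By Lemma \ref{ring}, its extreme points are among
the $\varphi_r$. Choquet's theorem gives the existence of $\pi$. The
functions $r\mapsto\varphi_r(v)$, for $v\in V$, form an algebra which
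contains the constants and separates points. So $\pi$ is unique by the
Stone-Weierstrass theorem. The uniqueness implies that every $\varphi_r$
is extreme.
\end{proof}

As a consequence, we obtain a test for a virtual projective $R_n$-module
to become an actual projective module after enough inductions.

\begin{cor}
Let $v\in V$ be homogeneous of degree $n$. Then the following are
equivalent.
\begin{itemize}
\item[(i)] For all large $l$, every canonical basis vector of degree $l$
has a positive coefficient in $f^{l-n}v$.
\item[(ii)] $\varphi_r(v)>0$, for all $r\in\Omega$.
\end{itemize}
\end{cor}
\begin{proof}
Since $\varphi_r(f^lv_0)=1$, the form $\varphi_r$ is nonzero on some
canonical basis vector of degree $l$. So (i) implies (ii). Suppose that
(i) fails. Then, for infinitely many $l$, there is a coordinate $b_l^*$ of
degree $l$ with $b_l^*(f^{l-n}v)\le0$. For $v'$ of degree $d\le l$, put
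$\psi_l(v')=b_l^*(f^{l-d}v')/b_l^*(f^lv_0)$. A limit point of the $\psi_l$
is a harmonic form whose value at $v$ is nonpositive. By Theorem
\ref{main}(3), (ii) fails.
\end{proof}

We end by writing out the answer in three cases.

\begin{Ex}
Let $\g=\mathfrak{sl}_h$. Then $\s$ has as a basis the matrix powers
$p_m=f(z)^m$, for $m$ not divisible by $h$. The extreme harmonic forms for
the Hecke algebras at a primitive $h^{th}$ root of unity are given by
$$
p_m\mapsto\sum_{i=1}^{h-1}\frac{\sin(im\pi/h)}{\sin(m\pi/h)}
\sum_{k\ge1}r_{ik}^m\qquad(m\ge2).
$$
The coefficients for $i=1$ and $i=h-1$ are $1$ and $(-1)^{m-1}$. So the two
end nodes reproduce the two sequences in Thoma's formula, and every other
node adds a sequence.
\end{Ex}

\begin{Ex}
Let $\g$ be of type $D_4$, with central node $2$, and write
$P_i=\sum_kr_{ik}^m$. For $m\ge2$ prime to $6$, the ring $V$ has one
generator of degree $m$, and its value is $P_1+P_3+P_4+2\cos(m\pi/6)P_2$.
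For $m\equiv3$ modulo $6$, it has two generators, with values $P_1-P_3$
and $P_3-P_4$.
\end{Ex}

\begin{Ex}
Let $\g$ be of type $E_8$. Then $V$ has one generator in each degree prime
to $30$, and the boundary depends on eight sequences. The weights $m_i$ in
the inequality defining $\Omega$ are proportional to the eight masses of
the affine Toda theory of type $E_8$ \cite{FLO}.
\end{Ex}

\end{document}
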